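\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\hh}{\mathfrak h}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsu}{\mathfrak{su}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Random matrix potentials and Furstenberg groups]
{Schr\"odinger operators with random matrix potentials and their Furstenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

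\begin{document}
\begin{abstract}
We classify, up to finite index, the Zariski closures of the groups generated by the transfer matrices of Schr\"odinger operators on the line with independent identically distributed Hermitian $d\times d$ cell potentials, assuming only irreducibility at one energy. For real potentials it follows that no Lyapunov exponent vanishes outside a discrete set of energies, unless $d=10,126,1716,\dots$. For each of these $d$ we use Darboux factorization to construct an irreducible Bernoulli model with absolutely continuous spectrum. As an application we prove localization at all energies for the continuum Anderson--Bernoulli model with any number of coupled channels.
\end{abstract}
\maketitle

\section{Introduction}

That disorder destroys conduction in one dimension is a basic principle of the theory of random operators. Its proofs go back to Furstenberg's theorem on products of random matrices \cite{F} and to Goldsheid, Molchanov and Pastur \cite{GMP}. For scalar Anderson models on the line, including Bernoulli ones, Damanik, Sims and Stolz \cite{DSS} showed that the Lyapunov exponent is positive outside a discrete set of energies, whatever the shape of the single-site potential, and deduced localization.

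With several channels the question is whether \emph{all} the Lyapunov exponents are non-zero. Goldsheid and Margulis \cite{GM} related it to the Zariski closure of the group generated by the transfer matrices, which we call the Furstenberg group. On the discrete strip this leads to localization under broad assumptions \cite{KLS,MS}. In particular, Goldsheid \cite{G} proved that the exponents are distinct at all but finitely many energies if the values of the potential generate the Jordan algebra of real symmetric matrices.

We consider the continuum operators
\begin{equation}\label{L}
 L=-D^2+\sum_{n\in\mathbb Z}U_n(x-n),\qquad D=\frac{d}{dx},
\end{equation}
where the $U_n$ are independent, identically distributed, uniformly bounded Hermitian $d\times d$ matrix functions supported on $[0,1]$. The extension of the Damanik--Sims--Stolz theorem to $d>1$ was begun by Boumaza and Stolz \cite{BoS}. Boumaza \cite{B09} proved localization for real potentials wherever the Furstenberg group is the full symplectic group. The difficulty is to find this group, since the transfer matrices are not explicit. As far as we know, this has been done only for piecewise constant potentials, either with two channels at large energies, or with short cells on a bounded energy interval \cite{BoS,B09,B13}; see the survey \cite{B23}.

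In this paper we determine the possible Furstenberg groups for arbitrary cell potentials. Call $L$ \emph{irreducible} if at some complex energy its transfer matrices have no common non-trivial invariant subspace. For $d=1$ this just means that the potential is random. For $d>1$ it holds, for instance, when the possible mean values $\int_0^1U_n\,dx$ have no common non-trivial invariant subspace.

We show that for irreducible $L$ the Lie algebra of the Furstenberg group is the same, up to conjugation, at all energies outside a discrete set, and belongs to a short list (Theorem \ref{T1}). The list splits into two types (Theorem \ref{T2}). For the first type the scalar result survives, and no exponent vanishes. For the second, all periodic realizations of $L$ have the same spectrum, and the absolutely continuous spectrum of $L$ fills it. For real potentials the second type occurs if and only if
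\begin{equation}\label{exc}
 d=\binom{4j+1}{2j}=10,\ 126,\ 1716,\ \dots,\qquad j\ge1
\end{equation}
(Theorem \ref{T4}). The first example is $L=(-D+F)(D+F)$, where $F(x)$ acts on $\Lambda^2\R^5$ by $F\alpha=*(q(x)\wedge\alpha)$ with a random vector $q(x)\in\R^5$. Eight of its twenty exponents vanish at positive energies. For the models of \cite{B09}, on the other hand, we remove the restrictions on the energy, the cell length and the number of channels (Theorem \ref{T3}).

The proof starts from the observation that the involution separating growing and decaying Floquet solutions lies in the Lie algebra of the Furstenberg group. This allows us to use the classification of representations with a two-weight cocharacter, developed by Deligne \cite{D} and Serre \cite{S} for Shimura varieties and Hodge--Tate modules. Filip \cite{Fi} used Hodge theory in a similar spirit to describe the zero exponents of the Kontsevich--Zorich cocycle, and both families of our second type appear in his list. One of them, $SO^*(2d)$ with odd $d$, is known to produce absolutely continuous spectrum for random Dirac operators, by the work of Sadel and Schulz-Baldes \cite{SSB}.

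\section{Transfer matrices and Floquet involutions}

Let $\mathcal S$ be the support of the law of $U_0$ in the $L^1$ topology. We call its elements \emph{letters}, and their finite non-empty sequences \emph{words}. A word $v$ of length $n$ defines a potential $U_v$ on $[0,n]$, and an $n$-periodic operator $L_v$. Let $T_v(\lambda)\in SL(V)$, $V=\CC^{2d}$, be the transfer matrix of $\psi''=(U_v-\lambda)\psi$ acting on $\Psi=(\psi,\psi')$. It is entire in $\lambda$ and continuous in the letters. Its eigenvalues are called multipliers.

The \emph{Furstenberg group} $G(\lambda)$ is the complex Zariski closure of the semigroup of all $T_v(\lambda)$. We write $G^0(\lambda)$ for its identity component and $\g(\lambda)$ for its Lie algebra. The group does not change if we take letters only from a countable dense subset of $\mathcal S$, and we do so until the end of Section 3. A property holds for \emph{generic} $\lambda$ if it holds outside a countable set.

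We will repeatedly use the following facts. The span of a set of holomorphic vector functions on a domain in $\CC$ agrees, outside a discrete set, with a holomorphic family of subspaces on the whole domain: one cancels the common zeros of the Pl\"ucker coordinates. We call this family the holomorphic span. The same applies to common kernels, in particular to commutants. Inclusions between holomorphic families which hold generically hold everywhere. Finally, by Burnside's theorem, a set of holomorphic operators which is irreducible at one point is irreducible outside a discrete set.

Introduce on $V$ the Hermitian form $h(\Psi,\Psi)=-\im(\psi^*\psi')$ of signature $(d,d)$, and denote the $h$-adjoint by $\dagger$. The equation gives
\begin{equation}\label{flux}
 \frac{d}{dx}h(\Psi,\Psi)=\im\lambda\,|\psi|^2,\qquad T_v(\bar\lambda)^\dagger T_v(\lambda)=I.
\end{equation}
Thus for $\im\lambda>0$ the matrix $T_v$ strictly increases $h$ on non-zero vectors, and has no multipliers on the unit circle. Let $u_v$ and $s_v$ be the sums of its root spaces for the multipliers outside and inside the circle. Iterating $T_v^{-1}$ and $T_v$, we see that $h>0$ on $u_v$ and $h<0$ on $s_v$. For $\im\lambda<0$ the signs are reversed. Hence both spaces have dimension $d$, and
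\begin{equation}\label{trans}
 u_v(\lambda)\cap s_w(\lambda)=0\quad\text{for all words $v,w$ and all }\lambda\notin\R.
\end{equation}
The \emph{Floquet involution} $S_v(\lambda)$ equals $1$ on $u_v$ and $-1$ on $s_v$. It is holomorphic in $\CC\setminus\R$.

Let $B_v$ be the discrete set where the number of distinct multipliers is not maximal. Outside $B_v$ the multipliers and the projectors on their root spaces are locally holomorphic, and at $B_v$ they have at most algebraic singularities \cite[II.1]{Kato}. So $S_v$ continues through every real $\lambda\notin B_v$ from the upper and from the lower half-plane. Denote the continuations by $S_v^+$ and $S_v^-$.

For such real $\lambda$ write $V=V_-\oplus V_0\oplus V_+$ according to whether the multipliers lie inside, on or outside the unit circle. The spaces $V_\pm$ are isotropic, dual to each other and orthogonal to $V_0$. Let $Y_v=-Y_v^\dagger$ act on the three summands as $-1,0,1$. The next lemma is a form of Krein's theory of the multipliers of the first and second kind \cite{YS}.

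\begin{lemma}\label{Lkrein}
For real $\lambda\notin B_v$ we have $S_v^\pm=Y_v\pm K_v$. Here $K_v=K_v^\dagger$ vanishes on $V_\pm$, and on $V_0$ it is an involution with $h(K_vx,x)>0$ for $x\ne0$.
\end{lemma}

\begin{proof}
Let $\tau$ be a branch of the multipliers which is unimodular at the given point. By (\ref{flux}), $1/\overline{\tau(\bar\lambda)}$ is also a branch. It has the same value at this point, so it equals $\tau$. Thus locally $|\tau|>1$ in one half-plane and $|\tau|<1$ in the other. The root space of $\tau$ at our point is orthogonal to all other root spaces, hence non-degenerate. It is a limit of positive subspaces if $|\tau|>1$ in the upper half-plane, and of negative ones otherwise. So it is definite, and we let $K_v$ act on it by the sign of $h$.
\end{proof}

Put $\lambda=-\kappa^2$ with $\re\kappa\ge0$. In the coordinates $\psi\pm\psi'/\kappa$ the usual Volterra estimate gives
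\[
 T_v^{\pm1}=\diag(e^{\pm n\kappa}I,e^{\mp n\kappa}I)+O(e^{n\re\kappa}/|\kappa|).
\]
Considering separately the sequences with $\re\kappa$ bounded and with $\re\kappa\to\infty$, we see that the multipliers form two groups of $d$, with
\begin{equation}\label{as}
 \tau=e^{\pm n\kappa}(1+o(1))\quad\text{uniformly as }|\lambda|\to\infty.
\end{equation}

\begin{lemma}\label{Lin}
For generic non-real $\lambda$ all $S_v(\lambda)$ belong to $\g(\lambda)$. For generic real $\lambda$ so do all $S_v^\pm(\lambda)$.
\end{lemma}

\begin{proof}
Fix $v$ and cover $\CC\setminus B_v$ by countably many small discs. Let $\tau_j$ be the distinct multipliers on one of them, and $P_j$ the corresponding projectors. The involution in question is $\sum\epsilon_jP_j$, where $\epsilon_j$ is the sign of $\log|\tau_j|$ in the relevant half-plane.

The Zariski closure of the powers of $T_v$ contains the semisimple part $\sum\tau_jP_j$. It therefore contains every $\sum t_jP_j$ such that the $t_j\in\CC^*$ satisfy all the relations $\prod\tau_j^{m_j}=1$, $m_j\in\mathbb Z$. At a generic point, each such relation holds identically on the disc. Continue it inside the half-plane along a path avoiding $B_v$ on which $\re\kappa\to\infty$. The signs $\epsilon_j$ do not change, so (\ref{as}) gives $\sum m_j\epsilon_j=0$. Hence $\sum t^{\epsilon_j}P_j\in G(\lambda)$ for all $t\in\CC^*$, and we differentiate at $t=1$.
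\end{proof}

For real $\lambda$ the algebra $\g=\g(\lambda)$ is stable under $\dagger$, so $\g_\R=\g\cap\fsu(h)$ is a real form of it. The following version of the Cayley transform, modelled on the $SL_2$-orbits of Hodge theory, will serve both to compare $S_v^+$ with $S_v^-$ and to identify $\g_\R$.

\begin{lemma}\label{Lcayley}
Let $\lambda\in\R\setminus B_v$. Suppose that $\g$ acts irreducibly on $V$ and contains $S_v^\pm$, and that $K_v\ne0$. Then $\g$ contains an involution $J=J^\dagger$ with $h(Jx,x)>0$ for all $x\neq0$, which is $G^0$-conjugate to both $S_v^+$ and $-S_v^-$.
\end{lemma}

\begin{proof}
Both $Y=Y_v$ and $K=K_v$ lie in $\g$. If $Y=0$, take $J=K$. Otherwise grade $\g=\bigoplus_{|j|\le2}\g_j$ by $\ad Y$. Every $\g_j$ is stable under $\dagger$, so $\g_1$ has a basis of elements $X_i=X_i^\dagger$. Since $X_i^2K=KX_i^2=0$, we have
\[
 N:=\sum X_iKX_i=-\tfrac12\sum[X_i,[X_i,K]]\in\g_2,\qquad N=N^\dagger.
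\]
For $x\in V_-$ we have $h(Nx,x)=\sum h(KX_ix,X_ix)\ge0$, with equality exactly on the subspace $E=\{x\in V_-:\g_1x=0\}$. This subspace is preserved by $\g_0$ and killed by $\g_{-1}$ and $\g_{-2}$. It therefore generates the submodule $E+\g_2E\subset V_-\oplus V_+$, and $E=0$ because $V_0\ne0$. Thus $h(Nx,x)$ is positive definite on $V_-$, and $N:V_-\to V_+$ is bijective.

The algebra $\g\subset\fsl(V)$ is irreducible, hence semisimple. By the Jacobson--Morozov theorem there is $M\in\g$ with $[[N,M],N]=2N$, and we may replace $M$ by its component in $\g_{-2}$. As $N^2=0$, this equation reads $NMN=N$. So $M:V_+\to V_-$ is inverse to $N$, whence $M=M^\dagger$ and $[N,M]=Y$. Then $J=K+N+M$ is a self-adjoint involution with $h(Jx,x)>0$. The subgroup $SL_2\subset G^0$ generated by $N$ and $M$ commutes with $K$, and conjugates $N+M$ to $Y$ and to $-Y$.
\end{proof}

\section{Classification of the Furstenberg groups}

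In this section and the next $L$ is assumed irreducible. We first show that the Floquet involutions leave no room for extra symmetry.

\begin{lemma}\label{Lliou}
Let $\mathcal C(\lambda)\subset\End V$, $\lambda\in\CC$, be a holomorphic family of subspaces, invariant under conjugation by all $T_v(\lambda)$ and commuting with all $S_v(\lambda)$ for non-real $\lambda$. Then $\mathcal C(\lambda)$ consists of scalars.
\end{lemma}

\begin{proof}
Let $r=\dim\mathcal C$, and let $t_v(\lambda)$ be the trace of $\Ad T_v$ on $\mathcal C$. This is an entire function. For non-real $\lambda$ we have $\mathcal C\subset\End u_v\oplus\End s_v$, so $t_v$ is a sum of $r$ ratios of multipliers lying on the same side of the unit circle. By (\ref{as}) every multiplier satisfies $\bigl|\log|\tau|\bigr|=n\re\kappa+o(1)$, so these ratios are bounded. They tend to $1$ as $\lambda\to i\infty$. By Liouville's theorem $t_v\equiv r$.

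If $G(\lambda)$ acts irreducibly on $V$, it is reductive. Its representation on $\mathcal C(\lambda)$ has constant character and hence is trivial, so $\mathcal C(\lambda)$ is scalar by Schur's lemma. The remaining $\lambda$ follow by continuity.
\end{proof}

We recall the classification mentioned in the introduction (\cite[1.3.9]{D}, \cite[\S3 and Annexe]{S}). Suppose that a simple complex Lie algebra acts irreducibly and contains a semisimple element $S$ with exactly two eigenvalues. Then, up to isomorphism and rescaling of $S$, we have one of the following:
\begin{itemize}
\item[(a)] $\fsl_m$ acting on $\CC^m$;
\item[(b)] $\fsp_{2m}$ or $\fso_{2m}$ acting on $\CC^{2m}$, the eigenspaces of $S$ being maximal isotropic;
\item[(c)] $\fso_m$ in a spin or half-spin representation, $S$ being the coweight $(1,0,\dots,0)$;
\item[(d)] $\fsl_m$ acting on $\Lambda^k\CC^m$, with $S=\diag(m-1,-1,\dots,-1)$.
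\end{itemize}

\begin{theorem}\label{T1}
For an irreducible operator (\ref{L}) there is a discrete set $X\subset\CC$ such that all the algebras $\g(\lambda)$, $\lambda\notin X$, are conjugate to one and the same algebra from the following list.

Type I: $\fsl_{2d}$; $\fsp_{2d}$; $\fso_{2d}$ with even $d\ge4$; $\fso_m$ in a spin or half-spin representation, with $m=7$ or $m\ge9$.

Type II: $\fso_{2d}$ with odd $d\ge3$; $\fsl_{2k}$ acting on $\Lambda^k\CC^{2k}$, with $k\ge3$.
\end{theorem}

\begin{proof}
\emph{Step 1: for generic $\lambda$ the algebra $\g(\lambda)$ acts irreducibly.}
Let $\Gamma$ be the countable group of matrix functions generated by the $T_v$. For $m\ge1$ take the holomorphic commutant of $\{g^m:g\in\Gamma\}$. It satisfies the assumptions of Lemma \ref{Lliou}, because $S_v$ is a polynomial in $T_v^m$. So for generic $\lambda$ the commutant of $\{g(\lambda)^m\}$ is scalar for every $m$. Taking $m=[G:G^0]$, we see that $G^0(\lambda)$ has scalar commutant. Being normal in an irreducible group, it is completely reducible, and hence irreducible. In particular, $\g(\lambda)$ is semisimple.

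\emph{Step 2: an entire family of subspaces.}
Fix a letter $a$. In each half-plane let $\hh(\lambda)$ be the holomorphic span of the $gS_ag^{-1}$, $g\in\Gamma$. On a small disc around a point of $\R\setminus B_a$ these two families continue to $\hh^\pm$, defined in the same way by $S_a^\pm$. At generic points $\hh^\pm$ is the span of all $G(\lambda)$-conjugates of $S_a^\pm$. At a generic real point either $K_a=0$ and $S_a^+=S_a^-$, or $S_a^+$ is conjugate to $-S_a^-$ by Step 1 and Lemmas \ref{Lin}, \ref{Lcayley}. Hence $\hh^+=\hh^-$, and $\hh$ is a single holomorphic family on $\CC\setminus(B_a\cap\R)$.

Near $\lambda_0\in B_a\cap\R$ the function $S_a$ continues from the upper half-plane to a meromorphic function of some root of $\lambda-\lambda_0$. So $\hh$ has a limit at $\lambda_0$, and it extends holomorphically to $\CC$.

\emph{Step 3: for generic non-real $\lambda$ the algebra $\g(\lambda)$ is simple and equals $\hh(\lambda)$.}
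Write $\g=\bigoplus\g^{(i)}$ with simple $\g^{(i)}$, and accordingly $V=\bigotimes V^{(i)}$. Each non-zero component of $S_v\in\g$ is semisimple with at least two eigenvalues on its factor. Two such components would give $S_v$ at least three eigenvalues, so $S_v$ lies in one ideal. If $S_v$ and $S_w$ acted on different factors, we would have $u_v\cap s_w\ne0$, contrary to (\ref{trans}). Thus all $S_v$ lie in the same ideal $\g^{(1)}$.

Each $T_v$ commutes with $S_v$ and so normalizes $\g^{(1)}$. Therefore the non-zero ideal $\hh$ equals $\g^{(1)}$. Now Lemma \ref{Lliou} applies to the holomorphic commutant of $\hh$, and shows that there are no other ideals.

\emph{Step 4: the exceptional set is discrete.}
By continuity, for every $\lambda$ the space $\hh(\lambda)$ is a subalgebra of $\fsl(V)$ normalized by $G(\lambda)$. Consider three conditions: $G$ is irreducible on $V$, $\hh$ is irreducible on $V$, and $G$ is irreducible on $\hh$. They hold at some point, and hence outside a discrete set $X$.

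Let $\lambda\notin X$. Then $\hh$ is semisimple and, by Schur's lemma, is its own normalizer in $\fsl(V)$. So $\g\subset\hh$, and the third condition gives $\g=0$ or $\g=\hh$. But $G$ is infinite. For non-real $\lambda$ this is clear from the multipliers. For real $\lambda$ it holds because an irreducible finite group cannot preserve an indefinite Hermitian form. Thus $\g=\hh$ outside $X$.

Semisimple subalgebras are rigid: every nearby subalgebra of the same dimension is conjugate to the given one by an element close to the identity \cite{R}. Since $\CC\setminus X$ is connected, all the $\g(\lambda)$, $\lambda\notin X$, are conjugate. It remains to apply the list (a)--(d) to $S_a$. Its eigenvalues have equal multiplicities, which in case (d) forces $m=2k$. The omitted small values of the parameters give either non-simple algebras or repetitions.
\end{proof}

The proof also shows that $\g(\lambda)$ is holomorphic outside $X$. By continuity in the letters and in $\lambda$, we conclude that for \emph{every} word in $\mathcal S$
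\begin{equation}\label{all}
 S_v(\lambda)\in\g(\lambda)\ \ (\lambda\notin X\cup\R),\qquad
 S^\pm_v(\lambda)\in\g(\lambda)\ \ (\lambda\in\R\setminus(X\cup B_v)).
\end{equation}

\section{Lyapunov exponents and absolutely continuous spectrum}

For real $\lambda$ the Lyapunov exponents of the transfer matrices have the form $\pm\gamma_1,\dots,\pm\gamma_d$ with $\gamma_1\ge\dots\ge\gamma_d\ge0$. By the theorem of Kotani and Simon \cite{KS}, the set where exactly $2j$ of these $2d$ numbers vanish is almost surely an essential support of the absolutely continuous spectrum of multiplicity $2j$. (To put (\ref{L}) in the real stationary setting, shift it by a uniformly distributed amount and, if necessary, write $L\oplus\bar L$ as a real operator.)

We also need two results on random walks. Let $G_1$ be a connected real semisimple linear Lie group with a closed Weyl chamber $\mathfrak a^+\subset\mathfrak a$. The Jordan projection $\ell(g)\in\mathfrak a^+$ is conjugate to the logarithm of the hyperbolic part of $g$. On an irreducible module $E$ with highest restricted weight $\chi_E$, the spectral radius of $g$ is $e^{\chi_E(\ell(g))}$. Consider a random walk on $G_1$ with a finite exponential moment, whose support generates a Zariski dense semigroup. Its exponents in any representation are the values of the restricted weights on the Lyapunov vector $\sigma\in\mathfrak a^+$. It is known that
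\begin{itemize}
\item[(W1)] no restricted root vanishes on $\sigma$ (\cite{GR,GM}, see also \cite{BQ});
\item[(W2)] $\sigma$ is an interior point of the closed convex cone in $\mathfrak a$ spanned by the Jordan projections of the semigroup (Breuillard and Sert \cite[Theorem 1.9 and \S5.1]{BrS}).
\end{itemize}
We take for $G_1$ the identity component of the Lie group $G(\lambda)\cap SU(h)$, and observe our walk at its returns to $G_1$. The return times have exponential tails, so the assumptions hold. The exponents are only multiplied by the mean return time.

\begin{theorem}\label{T2}
Let the operator (\ref{L}) be irreducible.

If it is of type I, then $\gamma_d(\lambda)>0$ outside a discrete set of energies, and almost surely $L$ has no absolutely continuous spectrum.

If it is of type II, then all the periodic operators $L_v$ have the same spectrum $\Sigma$, and almost surely $\sigma(L)=\sigma_{ac}(L)=\Sigma$. The multiplicity of the absolutely continuous spectrum is $2$ for $\fso_{2d}$, and $2\binom{2k-2}{k}$ for $\fsl_{2k}$.
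\end{theorem}

\begin{proof}
Fix a word $w$ and a point $\lambda_0\in\R\setminus(X\cup B_w)$. By Floquet theory, $\lambda_0\in\sigma(L_w)$ if and only if $K_w(\lambda_0)\ne0$.

\emph{Case $\lambda_0\in\sigma(L_w)$.}
By (\ref{all}) we can take $J$ from Lemma \ref{Lcayley}. Then $\Ad J=\exp(\frac\pi2\ad iJ)$ is a Cartan involution of $\fsu(h)$ which preserves $\g_\R$, and so is a Cartan involution of $\g_\R$. The element $J$ is described by (a)--(d), and this determines the real form:
\[
\begin{array}{l|l|l}
 \g&\g_\R&\text{restricted weights of }V\\ \hline
 \fsl_{2d}&\fsu(d,d)&\pm e_j,\ j\le d\\
 \fsp_{2d}&\fsp(2d,\R)&\pm e_j,\ j\le d\\
 \fso_{2d}&\fso^*(2d)&\pm e_j\text{ twice},\ j\le d/2;\quad 0\text{ twice if $d$ is odd}\\
 \fso_m,\text{ spin}&\fso(m-2,2)&\frac12(\pm e_1\pm e_2)\\
 \fsl_{2k},\ \Lambda^k&\fsu(2k-1,1)&\pm e_1;\quad 0\text{ with multiplicity }2\binom{2k-2}{k}
\end{array}
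\]
Every non-zero weight in the table is half of a restricted root. By (W1), the number of vanishing exponents is the multiplicity of the zero weight.

\emph{Case $\lambda_0\notin\sigma(L_w)$.}
We claim that $\gamma_d(\lambda_0)>0$ for both types. The involution $S_w\in\g$ is now holomorphic near $\lambda_0$. In the Lie algebra action on $\Lambda^dV$ it has the simple eigenvalue $d$, with eigenline $\Lambda^du_w$. Hence this line lies in an irreducible submodule $W(\lambda)$ occurring with multiplicity one. By rigidity the isotypic components depend continuously on $\lambda$, and so does $W(\lambda)$. The projector $\pi=\Lambda^d\bigl(\frac12(I+S_w)\bigr)$ on this line is a polynomial in the action of $S_w$, and vanishes on the other isotypic components.

Let $\lambda$ be non-real and close to $\lambda_0$, and let $v$ be any word. The line $\Lambda^du_v$ likewise lies in a single isotypic component. By (\ref{trans}) it is not killed by $\pi$, so it lies in $W$. The matrix $\Lambda^dT_v$ permutes the isotypic components and preserves this line, so it preserves $W$. Its spectral radius on $W$ is therefore
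\[
 r(T_v|_W)=\prod_{j=1}^{2d}\max(1,|\tau_j|),
\]
where the $\tau_j$ are the multipliers of $T_v$. By continuity this holds at $\lambda_0$ as well.

It follows that at $\lambda_0$ we have $r(T_v|_W)\ge r(\Lambda^{d-1}T_v)$ for all words, with strict inequality for the powers of $w$. So for every irreducible $E\subset\Lambda^{d-1}V$ the linear form $\chi_W-\chi_E$ is non-zero, and is non-negative on the cone in (W2). Hence it is positive on $\sigma$. This gives $\gamma_1+\dots+\gamma_d>\gamma_1+\dots+\gamma_{d-1}$, as claimed.

For type I the two cases together give $\gamma_d>0$ outside $X\cup B_w$. For type II they show that $\sigma(L_w)$ agrees with $\{\gamma_d=0\}$ outside a discrete set. Periodic spectra are closed and have no isolated points, so $\Sigma=\sigma(L_w)$ does not depend on $w$. Almost every realization of $L$ is a strong resolvent limit of translates of the operators $L_v$, whence $\sigma(L)\subset\Sigma$. The remaining statements follow from the Kotani--Simon theorem.
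\end{proof}

\begin{remark}
An irreducible operator is thus of type I as soon as two of its periodic realizations have different spectra. This happens if the difference of two letters is non-negative, and positive definite on some interval, since then the bottoms of their spectra differ.
\end{remark}

\section{Mean values of the potential and the Anderson--Bernoulli model}

We now give conditions which can be checked without solving the equation. For a word of length $n$ put $\langle v\rangle=\int_0^nU_v\,dx$. The matrices $\langle a\rangle$, $a\in\mathcal S$, will be called the \emph{means}.

Let $\lambda=-\kappa^2$ with large real $\kappa$. By the contraction principle the equation
\[
 R(x)=\int_{-\infty}^xe^{-2\kappa(x-y)}\bigl(U_v-R^2\bigr)(y)\,dy,
\]
with $U_v$ extended periodically, has a periodic solution $R=O(1/\kappa)$. It satisfies $R'+2\kappa R+R^2=U_v$, so the solutions of $\psi'=(\kappa+R)\psi$ solve the Schr\"odinger equation, and $2\kappa\int_0^nR\,dx=\langle v\rangle+O(\kappa^{-2})$. Decaying solutions are found in the same way. Thus $u_v$ and $s_v$ are the graphs $\psi'=(\pm\kappa+O(1/\kappa))\psi$, and in the coordinate $\psi$
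\begin{equation}\label{wkb}
 T_v|_{u_v}=e^{n\kappa}\Bigl(I+\frac{\langle v\rangle}{2\kappa}+O(\kappa^{-2})\Bigr),\qquad
 T_v|_{s_v}=e^{-n\kappa}\Bigl(I-\frac{\langle v\rangle}{2\kappa}+O(\kappa^{-2})\Bigr).
\end{equation}

\begin{prop}\label{P}
Suppose that there are at least two letters, and that the means have no common non-trivial invariant subspace in $\CC^d$. Then $L$ is irreducible. If, in addition, the real span of the means contains a matrix of rank one, then the algebra in Theorem \ref{T1} is $\fsl_{2d}$, $\fsp_{2d}$ or $\fso_{2d}$.
\end{prop}

\begin{proof}
Suppose that $G(-\kappa^2)$ has a non-trivial invariant subspace $E(\kappa)$ for every large $\kappa$. Use the coordinates $\frac12(\psi\pm\psi'/\kappa)$, in which $S_a\to\diag(I,-I)$ for every letter $a$. Any sequence $\kappa\to\infty$ has a subsequence along which $E(\kappa)$ converges. Since $E(\kappa)$ is invariant under $S_a$, the limit has the form $E_+\oplus E_-$, where $E_+$ and $E_-$ are the limits of $E(\kappa)\cap u_a$ and $E(\kappa)\cap s_a$. By (\ref{wkb}) both are invariant under all the means. So one of them is $\CC^d$ and the other is zero.

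Fix two different letters $a,b$. Far along the subsequence we have $u_a=E(\kappa)=u_b$ or $s_a=E(\kappa)=s_b$. As the sequence was arbitrary, $u_a=u_b$ or $s_a=s_b$ for every large $\kappa$, and by analyticity one of these holds identically. But $u_a$ and $s_a$ are the graphs of the Weyl matrices of $L_a$ on the two half-lines. A Weyl matrix determines the potential on its half-line, by the matrix Borg--Marchenko theorem \cite{GS}. Hence $a=b$, a contradiction.

Now suppose that $\g$ is a spin algebra or $\fsl_{2k}$ on $\Lambda^k$, as in Theorem \ref{T1}. Say that a list of $d$ elements of an abelian group has property (P) if for every index $i$ there are $j,l,p$, with all four indices different, such that $\nu_i+\nu_j=\nu_l+\nu_p$. For a maximal torus of $G^0$ whose Lie algebra contains $S_v$, the weights of $u_v$ have this property. Indeed, in the spin case they are $\frac12(1,\pm1,\dots,\pm1)$. We can make two independent changes of one sign if $m\ge7$ is odd, or of a pair of signs if $m\ge10$ is even. In the other case the weights correspond to the subsets of size $k-1$ (or $k$) of a set of $2k-1\ge5$ elements, and we can make two disjoint exchanges of elements.

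The normalizer of $G^0$ in $SL(V)$ has identity component $G^0$, and its number $N$ of components does not depend on $\lambda\notin X$. So $T_v^N\in G^0$. Its semisimple part commutes with $S_v$ and therefore lies in such a torus, since centralizers of tori are connected. Thus the eigenvalues of $T_v^N|_{u_v}$ have the multiplicative property (P). Letting $\kappa\to\infty$ in (\ref{wkb}), we find that the eigenvalues of $\langle v\rangle$ have property (P).

This is an algebraic condition on a matrix. It holds for all sums of means, and hence on their linear span. But it fails for the list $(\nu,0,\dots,0)$ with $\nu\ne0$.
\end{proof}

Real potentials preserve the Wronskian, so for them $G(\lambda)\subset Sp_{2d}$. Boumaza \cite[Theorem 1 and \S2.2]{B09} proved that if, for a real operator (\ref{L}), equality holds on an open interval of energies, then $L$ has exponential and strong dynamical localization on its compact subintervals. A discrete set carries no continuous spectrum, so Proposition \ref{P}, Theorem \ref{T1} and (W1) give the following result.

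\begin{theorem}\label{T3}
Let the potential be real and satisfy all the assumptions of Proposition \ref{P}. Then outside a discrete set of energies $G(\lambda)=Sp_{2d}$ and $\gamma_1>\dots>\gamma_d>0$. Almost surely $L$ has pure point spectrum, with exponential and strong dynamical localization on every compact interval avoiding this set.
\end{theorem}

In particular, this applies to the Anderson model
\[
 L=-D^2+U_{\rm per}(x)+\sum_{n\in\mathbb Z}\diag\bigl(\omega_{n,1}f_1(x-n),\dots,\omega_{n,d}f_d(x-n)\bigr).
\]
Here the $f_j$ are bounded real functions on $[0,1]$ with non-zero integrals, and the $\omega_{n,j}$ are bounded, non-constant, independent and identically distributed. The background $U_{\rm per}$ is bounded, real symmetric and $1$-periodic, and the non-zero off-diagonal entries of $\int_0^1U_{\rm per}\,dx$ are required to form a connected graph. Indeed, the span of the means then contains this matrix and all real diagonal matrices. After rescaling $x$, this includes the model of \cite{B09} for every cell length and every $d$.

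\section{Darboux factorization and explicit examples}

Let $F(x)$ be a smooth Hermitian matrix function vanishing near the integers. Consider the pair of operators related by the Darboux transformation
\begin{equation}\label{fact}
 L=A^*A=-D^2+F^2-F',\qquad \tilde L=AA^*,\qquad A=D+F.
\end{equation}
If on each cell $F$ is chosen independently from two profiles, then $L$ is a Bernoulli model of the form (\ref{L}), with means $\int_0^1F^2dx$. For $\kappa\ne0$ the substitution $z_\pm=\psi\pm\kappa^{-1}A\psi$ turns $L\psi=-\kappa^2\psi$ into
\begin{equation}\label{dirac}
 \begin{pmatrix}z_+\\z_-\end{pmatrix}'=
 \begin{pmatrix}\kappa I&-F\\-F&-\kappa I\end{pmatrix}
 \begin{pmatrix}z_+\\z_-\end{pmatrix}.
\end{equation}
At the integers the substitution does not depend on $F$, so $G(\lambda)$ can be computed from (\ref{dirac}).

\subsection*{Example 1. Closure by a constant conjugation.}
Adler and Veselov \cite{AV} studied the closure condition $\tilde L=CLC^{-1}$ with constant $C$, and used the fact that $L$ then commutes with the first order operator $C^{-1}A$. In the degenerate case $CF+FC=0$ this condition puts no differential constraint on $F$, which can therefore be random. For $d\ge3$ take
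\[
 C=\begin{pmatrix}I_{d-1}&0\\0&-1\end{pmatrix},\quad
 F=\begin{pmatrix}0&q\\q^\top&0\end{pmatrix},\quad
 U=\begin{pmatrix}qq^\top&-q'\\-q'^\top&|q|^2\end{pmatrix},\qquad q(x)\in\R^{d-1}.
\]
Then $(C^{-1}A)^2=-L$, so the Schr\"odinger equation splits into the two systems $\psi'=(\pm\kappa C-F)\psi$. For $\lambda>0$ both conserve $\psi^*C\psi$. A matrix in $U(d-1,1)$ has at least $d-2$ singular values equal to $1$, so at least $2(d-2)$ exponents vanish, and $\sigma_{ac}(L)=[0,\infty)$.

Choose a profile such that the vectors $q'(x)$ at the zeros of $q$ span $\R^{d-1}$. Then the values of $U$ generate the Jordan algebra of all real symmetric matrices. So the literal continuum analogue of Goldsheid's theorem \cite{G} is false for every $d\ge3$, and irreducibility of $L$ cannot be replaced by that of the values of the potential.

\subsection*{Example 2. Closure by complex conjugation.}
Let $d\ge3$ and $F=i\Omega$ with real skew-symmetric $\Omega(x)$. Now the closure condition is $\tilde L=\bar L$. Since $F^\top=-F$, the system (\ref{dirac}) conserves $z_+^\top z_-$, and $\g(\lambda)\subset\fso_{2d}$.

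By using bumps with disjoint supports, we can make $\int_0^1\Omega^\top\Omega\,dx$ any positive combination of real orthogonal projectors of rank two. These projectors span the real symmetric matrices, so their cone has non-empty interior. Take the two means to be an interior point $Q$ with simple spectrum and $Q+\varepsilon ee^\top$, where $e$ is a cyclic vector of $Q$ and $\varepsilon>0$ is small. By Proposition \ref{P}, $L$ is irreducible and $\g=\fso_{2d}$. For odd $d$ it is of type II. Its conducting channel is that of the Dirac operator (\ref{dirac}), as in \cite{SSB}.

\subsection*{Example 3. Exterior powers.}
Let $k\ge3$ and $d=\binom{2k-1}{k-1}$, and write $\Lambda^j=\Lambda^j\CC^{2k-1}$. For $q\in\R^{2k-1}$ let $\epsilon_q$ be exterior multiplication by $q$, and $\iota_q$ its adjoint. Let $\Theta:\Lambda^k\to\Lambda^{k-1}$ be the Hodge star for odd $k$, and $i$ times the Hodge star for even $k$. The bilinear form $q\wedge\alpha\wedge\beta$ on $\Lambda^{k-1}$ is symmetric for odd $k$ and skew for even $k$. Hence
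\[
 F=\Theta\epsilon_q=\iota_q\Theta^{-1}
\]
is a Hermitian operator on $\Lambda^{k-1}\cong\CC^d$, which is real for odd $k$.

Identify $(z_+,z_-)$ with $e_0\wedge z_++\Theta^{-1}z_-\in\Lambda^k(\CC e_0\oplus\CC^{2k-1})$. The matrix of (\ref{dirac}) becomes the natural action of
\[
 \kappa\bigl(2e_0e_0^\top-k^{-1}I\bigr)-qe_0^\top-e_0q^\top\in\fsl_{2k}.
\]
So $\g(\lambda)\subset\fsl_{2k}$ for any choice of the profiles $q(x)$.

Since $F^2=\iota_q\epsilon_q=|q|^2-\epsilon_q\iota_q$, the mean equals $(\tr Q)I-\hat Q$. Here $Q=\int_0^1qq^\top dx$ can be any real positive definite matrix, and $\hat Q$ is the derivation of $\Lambda^{k-1}$ induced by it. Take
\[
 Q_0=\diag(1,2,4,\dots,2^{2k-2}),\qquad (Q_1)_{ij}=1+\delta_{ij}.
\]
In the basis labelled by subsets, $\hat Q_0$ is diagonal with simple spectrum, while $\hat Q_1$ connects any two subsets differing by one exchange. They have no common non-trivial invariant subspace, so $L$ is irreducible by Proposition \ref{P}.

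The number $2d=\binom{2k}{k}$ is not a power of two, and the three classical algebras in Theorem \ref{T1} have dimension greater than $4k^2-1$. Therefore $\g=\fsl_{2k}$, and $L$ is of type II. For $\lambda>0$ the displayed matrix lies in $\fsu(2k-1,1)$, and $L\ge0$, so $\Sigma=[0,\infty)$.

\subsection*{Example 4. Jordan algebras.}
Let $\mathcal J$ be the space of real symmetric matrices, or of Hermitian matrices, or the real span of $I$ and $m-3$ anticommuting Hermitian involutions acting irreducibly on $\CC^d$. Take as letters the constant potentials $U$ equal to $0$ or to an element of a basis of $\mathcal J$. Then $T_U=\exp Z_U$ with
$Z_U=\left(\begin{smallmatrix}0&I\\U-\lambda&0\end{smallmatrix}\right)$.

Let $\nu_j$ be the distinct eigenvalues of $U$. The functions $\sqrt{\nu_j-\lambda}$ have different branch points, so for generic $\lambda$ their exponentials are multiplicatively independent. As in Lemma \ref{Lin}, this gives $Z_U\in\g(\lambda)$. The $Z_U$ generate the Tits--Kantor--Koecher algebra of $\mathcal J$, which is $\fsp_{2d}$, $\fsl_{2d}$, or $\fso_m$ in a spin or half-spin representation, respectively \cite{Sat}. Being semisimple, it is algebraic, and so equals $\g(\lambda)$.

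\medskip
Examples 2--4 show that every algebra in Theorem \ref{T1} occurs. For real potentials $\g$ must preserve a symplectic form. In type II this leaves only $\Lambda^k\CC^{2k}$ with odd $k$, since the invariant bilinear form of an irreducible module is unique up to a factor. Together with Theorem \ref{T2} this proves our final result.

\begin{theorem}\label{T4}
An irreducible operator (\ref{L}) with real symmetric potential and non-empty absolutely continuous spectrum exists if and only if $d$ is one of the numbers (\ref{exc}). With Hermitian potential, it exists if and only if $d\ge3$ is odd or $d=\binom{2k-1}{k-1}$ with $k\ge3$. In all these cases there are Bernoulli examples with smooth potential. For all other $d$, every irreducible operator of the respective class has $\gamma_d(\lambda)>0$ outside a discrete set of energies.
\end{theorem}

\section{Concluding remarks}

Conducting channels in disordered wires are usually explained by a symmetry class, that is, by extra operators or bilinear forms preserved by the transfer matrices. The real operators of Example 3 admit no such explanation. Outside a discrete set of energies only scalars commute with their transfer matrices, and the only invariant bilinear form is the Wronskian. Their zero exponents come from the representation in which the group acts.

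Three questions are not settled here. We have not described the singular spectrum in type II. We have deduced pure point spectrum only in the real symplectic case, although we expect it for all of type I. Finally, for reducible operators the invariant subspaces may be multivalued in $\lambda$, as in Example 1, and it would be interesting to know which Riemann surfaces arise in this way.

\end{document}
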